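# A 35/18-approximation for the bipartite travelling salesman problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given $n$ red and $n$ blue points in a metric space, the bipartite TSP asks for a shortest tour that alternates between the colours. The best known approximation ratio has been 2 since the 1990s. We give a deterministic polynomial-time algorithm with ratio $35/18<1.945$. The guarantee holds against the subtour linear program, so it also bounds the integrality gap.

## 1. Introduction

Let $G=(V,E)$ be the complete bipartite graph with colour classes $R$ (red) and $B$ (blue), where $|R|=|B|=n\ge2$. The costs $c\in\mathbb Q_{\ge0}^E$ satisfy the *quadrangle inequality*
$$c_{rb}\le c_{rb'}+c_{r'b'}+c_{r'b}\qquad(r,r'\in R,\ b,b'\in B).$$
This holds whenever the costs come from a metric on $V$. A *tour* is a Hamiltonian cycle of $G$, and the *bipartite TSP* asks for a cheapest tour.

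The problem is also known as the 1-delivery TSP or the pick-and-place problem: a vehicle of capacity one must move $n$ identical items to $n$ destinations. It contains the metric TSP, as one sees by placing a red and a blue point at every city.

### Previous results

Anily and Hassin [2] obtained ratio $5/2$ by combining Christofides' algorithm with a perfect matching. Chalasani, Motwani and Rao [5, 6] and Frank, Korte, Triesch and Vygen [9] obtained ratio 2. They use matroid intersection to find a spanning tree in which all vertices of one colour have degree at most two, and then double the tree. Baltz and Srivastav [3] showed that both guarantees are tight, even on Euclidean instances.

To my knowledge, it has remained open whether any ratio below 2 is achievable in general metrics. The improvement of Christofides' ratio in [11] lowers only the bound $5/2$, and by a tiny amount. The recent algorithm of He and Zhang [10] for arbitrary vehicle capacity has ratio 4.

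Christofides' step from 2 to $3/2$ does not carry over directly. The second copy of the tree corrects parities, but it also provides the capacity needed to balance red against blue.

### The new result

The *subtour LP* is
$$L=\min\{c\cdot x:\ x\ge0,\ \ x(\delta(v))=2\ \ (v\in V),\ \ x(\delta(S))\ge2\ \ (\emptyset\ne S\subsetneq V)\}.$$
Every tour costs at least $L$.

**Theorem 1.** A deterministic polynomial-time algorithm finds a tour of cost at most $\frac{35}{18}L$. Hence the bipartite TSP has a $35/18$-approximation algorithm, and its subtour LP has integrality gap at most $35/18$.

**Corollary 2.** The same approximation ratio holds for the metric 1-delivery TSP in which the vehicle must start and finish empty at a given depot.

### Approach and credits

The starting point is Sorge's treatment of Eulerian extension [15]. He makes the required connections explicit as *hints* and views degree balancing as a bipartite matching problem. He then asks for a *conjoining* matching, one whose edges also realize the hints. Finding such a matching is NP-hard. His thesis studies parameterized algorithms and considers neither the bipartite TSP nor approximation.

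We use this idea as follows. Tours correspond to Eulerian extensions in a two-layer graph (Lemma 3). In the doubled tree, some edges serve only for connectivity, and we classify them by the LP value of their fundamental cuts.

- If the value is large, parity correction is cheaper than doubling (Section 3).
- If the value is small, we treat the edge as an optional hint. Balancing edges that realize the hint let us remove copies of the tree edge. The resulting conjoining problem can be approximated by a sequence of minimum-cost circulations (Section 4). This is the main new step.

The tree is that of [5, 6, 9]. The fractional parity correction follows An, Kleinberg and Shmoys [1] and Sebő [13]. Deleting tree edges that are alone in a small cut is an idea of Sebő and van Zuylen [14]. We combine the circulations by the local-ratio method [4].

## 2. Preliminaries

We identify edge sets with their incidence vectors. For $S\subseteq V$, let $\delta^+(S)$ be the set of edges whose red end is in $S$ and whose blue end is not. Let $\delta^-(S)=\delta(S)\setminus\delta^+(S)$. For $y\in\mathbb R^E$, put
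$$\partial y(S)=y(\delta^+(S))-y(\delta^-(S)),\qquad \beta(S)=|S\cap R|-|S\cap B|.$$
Fix an optimal LP solution $x$, which can be computed in polynomial time. The degree constraints give
$$\partial x(S)=2\beta(S)\qquad(S\subseteq V).\tag{1}$$

We use three standard facts; see [12].

- **Matroid intersection** [7]. The intersection of two matroid base polytopes on the same ground set is the convex hull of the common bases. A cheapest common base can be found in polynomial time.
- **Joins** [8]. Let $Q$ be an even set of vertices in a connected graph with nonnegative costs. A $Q$-join is an edge set whose odd-degree vertices are exactly $Q$. A cheapest $Q$-join can be found in polynomial time. It costs at most $c\cdot y$ for every $y\ge0$ such that $y(\delta(X))\ge1$ whenever $|X\cap Q|$ is odd.
- **Flows.** A feasible minimum-cost flow problem with integer supplies and finite integer lower and upper bounds has an integral optimum, computable in polynomial time.

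### Tours from Eulerian extensions

A *plan* is a weakly connected directed multigraph $H$ on $V$ with two properties. Every arc is an orientation of an edge of $G$. The net outflow (outdegree minus indegree) is $2$ at every red vertex and $-2$ at every blue vertex. Its cost $c(H)$ counts arcs with multiplicity.

**Lemma 3.** From a plan $H$ one can compute in polynomial time a tour of cost at most $c(H)$.

*Proof.* Putting $1/2$ on every arc gives a flow with net outflow $\beta(\{v\})$ at every vertex $v$. By flow integrality, some subset $H_1$ of the arcs has these net outflows. So does its complement $H_0$.

Build a digraph on $V\times\{0,1\}$. Put $H_1$ in layer 1 and the reverse of $H_0$ in layer 0. Add the *service arcs* $(r,0)\to(r,1)$ for $r\in R$ and $(b,1)\to(b,0)$ for $b\in B$. Every vertex now has equal indegree and outdegree. The digraph is weakly connected because $H$ is, so it has an Euler tour.

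Only service arcs change the layer, so red and blue service arcs alternate along the Euler tour. Their cyclic order is therefore a tour of $G$. Between two consecutive service arcs, the Euler tour follows a walk in $G$ whose ends have opposite colours. By repeated use of the quadrangle inequality, the direct edge costs no more than this walk. ∎

### The tree

Fix a vertex $b_0\in B$.

**Lemma 4.** One can compute in polynomial time a spanning tree $T$ with $c(T)\le L$ in which $b_0$ has degree 1 and every other blue vertex has degree 2.

*Proof.* Restrict $x$ to $G-b_0$. The restriction has total value $2n-2$. For every nonempty $S\subseteq V\setminus\{b_0\}$,
$$x(E[S])=|S|-\tfrac12x(\delta(S))\le|S|-1.$$
So the restriction lies in the spanning tree polytope of $G-b_0$, and in particular its entries are at most 1. It also lies in the base polytope of the partition matroid that allows two edges at each blue vertex.

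A cheapest common base therefore costs at most the restriction of $x$. Add a cheapest edge at $b_0$, whose cost is at most $\sum_{f\in\delta(b_0)}c_fx_f$. ∎

Root $T$ at $b_0$. Every blue vertex has exactly one child, so the edges joining red vertices to their parents form a perfect matching $N$. Let $Z=T\setminus N$.

For $e\in T$, let $S_e$ be the vertex set of the subtree below $e$. Any two such sets are nested or disjoint. The only tree edge in $\delta(S_e)$ is $e$. Since $N$ is a perfect matching,
$$\beta(S_e)=1\quad(e\in N),\qquad\beta(S_e)=0\quad(e\in Z).$$
The *width* of $e\in Z$ is $w_e=x(\delta(S_e))\ge2$. By (1),
$$x(\delta^+(S_e))=x(\delta^-(S_e))=w_e/2\qquad(e\in Z).\tag{2}$$
Our two constructions trade off against each other through the quantity
$$I=\sum_{e\in Z}c_e\,(4-w_e)^+,\qquad\text{where }a^+=\max(a,0).$$

## 3. The first tour: parity correction

**Proposition 5.** One can compute in polynomial time a tour whose cost $A$ satisfies
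$$5A\le6c(T)+4c(N)+L+I.$$

*Proof.* Contract the edges of $N$, keeping parallel edges. Then $Z$ is a spanning tree of $G/N$. Let $Q$ be its set of odd-degree vertices, and let $J\subseteq E\setminus N$ be a cheapest $Q$-join in $G/N$.

*The cost of $J$.* Let $\chi_e$ be the unit vector of $e$, and define
$$y=\frac15\Big(x+\sum_{e\in Z}\big(1+(4-w_e)^+\big)\chi_e\Big).$$
Consider a cut $\delta(X)$ of $G/N$ with $|X\cap Q|$ odd. It is a cut of $G$ that contains no edge of $N$ and an odd number of edges of $Z$.

- If it contains at least three edges of $Z$, its $y$-value is at least $(2+3)/5=1$.
- If it contains exactly one edge $e\in Z$, it equals $\delta(S_e)$. Its $y$-value is then $(w_e+1+(4-w_e)^+)/5\ge1$.

Hence $c(J)\le c\cdot y=(L+c(Z)+I)/5$.

*The plan.* Regard the multiset union $Z\uplus J$ as a multigraph on $V$. The two ends of any edge of $N$ have degrees of equal parity in it. Let $N'\subseteq N$ consist of the edges whose ends have odd degree. All degrees in $Z\uplus J\uplus N'$ are even, so it has an orientation with net outflow zero everywhere.

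Add two red-to-blue copies of every edge of $N$. Whenever an edge of $N'$ was oriented from blue to red, cancel it against one of these copies. The result has the required net outflows and contains a copy of every edge of $T$. It is therefore a plan.

Repeat the construction with the reverse orientation of $Z\uplus J\uplus N'$. Each edge of $N'$ occurs three times in one plan and once in the other. The average cost of the two plans is thus $2c(N)+c(Z)+c(J)$. Applying Lemma 3 to the cheaper plan gives
$$5A\le10c(N)+6c(Z)+L+I=6c(T)+4c(N)+L+I.\qquad∎$$

## 4. The second tour: balancing edges that also connect

Fix $\kappa\in[2,4]$. Call $e\in Z$ *narrow* if $w_e\le\kappa$, and let $z(\kappa)$ be the total cost of the narrow edges. This section proves the following.

**Proposition 6.** One can compute in polynomial time a tour of cost at most
$$2c(T)+\frac{L-2c(N)-z(\kappa)}{2+3\kappa/2}.$$
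The computation depends on $\kappa$ only through the set of narrow edges.

### 4.1 Realizing hints

Call $F\subseteq E$ *admissible* if

- **(a)** $|\partial F(S_e)|\le1$ for every $e\in T$, and
- **(b)** $|F\cap\delta^+(S_e)|\le1$ and $|F\cap\delta^-(S_e)|\le1$ for every narrow $e$.

The set $F$ may contain tree edges.

Fix a total order of the narrow edges by nondecreasing cost. An edge $f\in E$ lies in $\delta(S_e)$ exactly when $e$ lies on the tree path between the ends of $f$. If this path contains a narrow edge, let $h(f)$ be the greatest such edge in the order. We say that $f$ *realizes* $h(f)$, and give $f$ the reward $g_f=c_{h(f)}$. If the path contains no narrow edge, then $f$ realizes nothing and $g_f=0$.

Define the linear objective
$$\ell_f=c_f-g_f-\sum_{e\in N}c_e\,\partial\chi_f(S_e)\qquad(f\in E).$$
The reward measures what $f$ saves on connectivity. The last term measures what it saves on balancing.

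**Lemma 7.** From an admissible set $F$ one can construct in polynomial time a plan of cost at most $2c(T)+\ell(F)$.

*Proof.* Let $D$ be the set of narrow edges realized by members of $F$. For $e\in T$, put $t_e=2\beta(S_e)-\partial F(S_e)$. By (a), $t_e\in\{1,2,3\}$ for $e\in N$, and $t_e\in\{-1,0,1\}$ for $e\in Z$. Let $H$ be the multiset union of the following arcs:

1. one red-to-blue copy of every $f\in F$;
2. $|t_e|$ copies of every $e\in T$, leaving $S_e$ if $t_e>0$ and entering $S_e$ if $t_e<0$;
3. two opposite copies of every $e\in Z\setminus D$ with $t_e=0$.

*Balance.* The net outflow from $S_e$ is $\partial F(S_e)+t_e=2\beta(S_e)$. The net outflow from $V$ is $0=2\beta(V)$. For a vertex $v$, subtract the equations of the subtrees at its children from the equation of the subtree at $v$. This shows that $v$ has net outflow $2\beta(\{v\})$.

*Connectivity.* The graph $H$ contains a copy of every edge in $F\cup(T\setminus D)$. We show by induction along the fixed order that the ends of every $e\in D$ are connected in $H$.

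Choose $f\in F$ with $h(f)=e$. The tree path between the ends of $f$ contains $e$, and all other members of $D$ on this path precede $e$. So the ends of every other edge on the path are connected in $H$. Together with $f$, this connects the ends of $e$. Hence $H$ is weakly connected.

*Cost.* The arcs in item 1 cost $c(F)$. The contributions of items 2 and 3 are as follows.

- An edge $e\in N$ contributes $(2-\partial F(S_e))\,c_e$.
- An edge $e\in Z\setminus D$ contributes at most $2c_e$.
- For $e\in D$, let $j=|F\cap\delta(S_e)|\ge1$. By (b), either $j=1$ and $|t_e|=1$, or $j=2$ and $t_e=0$. So $e$ contributes $(2-j)c_e$. At most $j$ members of $F$ realize $e$, so this is at most $2c_e-\sum_{f\in F:\,h(f)=e}g_f$.

Summing gives $c(H)\le2c(T)+\ell(F)$. ∎

**Lemma 8.** $\ell\cdot x\le L-2c(N)-z(\kappa)$.

*Proof.* By (1), $\partial x(S_e)=2$ for $e\in N$. Hence $\ell\cdot x=L-g\cdot x-2c(N)$, and it suffices to show that $g\cdot x\ge z(\kappa)$.

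For $\tau>0$, let $m(\tau)$ be the number of narrow edges of cost at least $\tau$. Deleting these edges splits $T$ into $m(\tau)+1$ components. An edge $f$ has $g_f\ge\tau$ exactly when it joins two different components.

If $m(\tau)\ge1$, the cut around each component has $x$-value at least 2. The edges between components then have total $x$-value at least $m(\tau)+1$. In all cases, $x(\{f:g_f\ge\tau\})\ge m(\tau)$. Integrating over $\tau>0$ gives $g\cdot x\ge z(\kappa)$. ∎

It remains to round $x$ to an admissible set. We first do this locally.

### 4.2 The local problems are circulations

Let $\mathcal L=\{S_e:e\text{ narrow}\}$ and $\mathcal L^*=\mathcal L\cup\{V\}$. For $U\in\mathcal L^*$, let $E_U$ be the set of edges for which $U$ is the smallest member of $\mathcal L^*$ containing both ends. The sets $E_U$ partition $E$. Let $x^U$ equal $x$ on $E_U$ and zero elsewhere. Put
$$\lambda=\frac1{2+\kappa/2}.$$

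**Lemma 9.** Given $U\in\mathcal L^*$ and rational weights $q$ on $E_U$, one can compute in polynomial time an admissible set $F_U\subseteq E_U$ with
$$q(F_U)\le\min\{0,\ \lambda\,q\cdot x^U\}.$$
The computation does not use $\lambda$.

*Proof.* Call the maximal members of $\mathcal L$ properly contained in $U$ the *children* of $U$. Let $U^\circ$ be $U$ with all its children removed. Then $T[U^\circ]$ is a tree, and each child $C$ hangs from a vertex $a_C\in U^\circ$. The set $E_U$ consists of the edges inside $U$ that are not inside a child.

Let $P_U$ be the polytope of vectors $y\in[0,1]^E$, supported on $E_U$, that satisfy
$$|\partial y(S_e)|\le1\qquad\text{for every edge }e\text{ of }T[U^\circ],\tag{3}$$
$$y(\delta^+(C))\le1,\quad y(\delta^-(C))\le1\qquad\text{for every child }C.\tag{4}$$

*Step 1: the integer points of $P_U$ are admissible.* Let $e\in T$. There are three cases.

- If $S_e$ contains $U$ or is disjoint from $U$, then no edge of $E_U$ lies in $\delta(S_e)$.
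- If $S_e$ is contained in a child $C$, then $E_U\cap\delta^\pm(S_e)\subseteq\delta^\pm(C)$. So (4) implies (a) and (b) for $e$.
- Otherwise $e$ is an edge of $T[U^\circ]$. It is not narrow, and (3) gives (a).

*Step 2: optimizing over $P_U$ is a circulation problem.* Build a network whose nodes are the vertices of $U^\circ$ and two nodes $C^+,C^-$ for each child $C$. It has the following arcs:

- each edge of $T[U^\circ]$, directed away from the root, with bounds $[-1,1]$;
- arcs $a_C\to C^+$ and $C^-\to a_C$ for each child $C$, with bounds $[0,1]$;
- for each $f=rb\in E_U$, an arc with bounds $[0,1]$ and cost $q_f$. Its tail is $r$ if $r\in U^\circ$, and $C^+$ if $r$ lies in the child $C$. Its head is $b$ if $b\in U^\circ$, and $C^-$ if $b$ lies in the child $C$.

The arcs of the first two kinds have cost zero and form a spanning tree of the network. So any values $y$ on the arcs of the third kind extend uniquely to a circulation, if we ignore the bounds.

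In this extension, the arc of $e\in T[U^\circ]$ carries $\partial y(S_e)$. The arc $a_C\to C^+$ carries $y(\delta^+(C))$, and the arc $C^-\to a_C$ carries $y(\delta^-(C))$. Thus the bounds hold exactly when $y\in P_U$. An integral minimum-cost circulation gives a set $F_U$ that minimizes $q$ over all of $P_U$.

*Step 3: $P_U$ contains $0$ and $\lambda x^U$.* This is clear for $0$. The entries of $\lambda x^U$ are at most $2\lambda\le1$. Condition (4) follows from (2), since $\lambda\kappa/2\le1$.

For (3), let $e$ be an edge of $T[U^\circ]$. Then $S_e\subseteq U$, and each child is contained in $S_e$ or disjoint from it. So each edge of $\delta(S_e)$ lies in exactly one of $E_U$ and $\delta(U)$. By (1),
$$\partial x^U(S_e)=2\beta(S_e)-x\big(\delta^+(S_e)\cap\delta^+(U)\big)+x\big(\delta^-(S_e)\cap\delta^-(U)\big).$$
Both $x$-values on the right lie in $[0,\kappa/2]$: they vanish if $U=V$, and otherwise (2) applies. Since $\beta(S_e)\in\{0,1\}$, we get $|\partial x^U(S_e)|\le2+\kappa/2=1/\lambda$. This proves (3) for $\lambda x^U$.

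By Steps 2 and 3, $F_U$ satisfies the stated bound. By Step 1, it is admissible. ∎

### 4.3 Combining the local solutions

The union of all local solutions need not be admissible. We will discard the solution inside a set whenever a previously chosen edge crosses that set. Each edge is charged in advance for the solutions it can displace.

**Lemma 10.** One can compute in polynomial time an admissible set $F$ with
$$\ell(F)\le\frac{\ell\cdot x}{2+3\kappa/2}.$$

*Proof.* The algorithm makes two passes.

*Upward pass.* Process the sets $U\in\mathcal L^*$ in order of nondecreasing size. For $f\in E_U$, put
$$q_f=\ell_f+\sum_{W\in\mathcal L:\ f\in\delta(W)}p_W.$$
Compute $F_U$ by Lemma 9, and set $p_U=-q(F_U)\ge0$.

Every $W$ in the sum is a proper subset of $U$, so $p_W$ is already known. All these numbers are integer combinations of the costs. Since $q\ge\ell$, we have $p_U\le\sum_f|\ell_f|$. Their encoding lengths are therefore polynomial.

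*Downward pass.* Start with $F=\emptyset$ and process the sets in order of nonincreasing size. If the current $F$ has no edge in $\delta(U)$, *accept* $U$ and add $F_U$ to $F$. Otherwise *reject* $U$.

*Admissibility.* We claim that, for each $e\in T$, at most one accepted set $U$ has $F_U\cap\delta(S_e)\ne\emptyset$. Each admissibility condition concerns a single cut $\delta(S_e)$, and each $F_U$ is admissible. So the claim implies that $F$ is admissible.

Suppose two accepted sets $U\ne U'$ both contribute an edge to $\delta(S_e)$. Each of them meets $S_e$ without being contained in it, so each contains $S_e$. They are therefore nested, say $U'\subsetneq U$.

An edge $f\in F_U\cap\delta(S_e)$ has one end in $S_e\subseteq U'$. Its other end lies outside $U'$, because $f\in E_U$. Thus $f\in\delta(U')$, and $U'$ was rejected. This contradiction proves the claim.

*Objective value.* Let $p=\sum_{U\in\mathcal L^*}p_U$. Every rejected set $W$ lies in $\mathcal L$ and has $|F\cap\delta(W)|\ge1$. Hence
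$$\ell(F)=q(F)-\sum_{W\in\mathcal L}|F\cap\delta(W)|\,p_W\le-\sum_{U\text{ accepted}}p_U-\sum_{W\text{ rejected}}p_W=-p.$$
Summing the guarantee of Lemma 9 over all $U\in\mathcal L^*$ gives
$$-p\le\lambda\,q\cdot x=\lambda\Big(\ell\cdot x+\sum_{W\in\mathcal L}x(\delta(W))\,p_W\Big)\le\lambda(\ell\cdot x+\kappa p).$$
Rearranging, $-p\le(\ell\cdot x)/(1/\lambda+\kappa)$. Finally, $1/\lambda+\kappa=2+3\kappa/2$. ∎

*Proof of Proposition 6.* Compute $F$ by Lemma 10. Turn it into a plan by Lemma 7, and then into a tour by Lemma 3. Lemma 8 gives the cost bound. Once the narrow edges are fixed, $\kappa$ and $\lambda$ appear only in the analysis. ∎

## 5. Proofs of the main results

*Proof of Theorem 1.* The algorithm is as follows.

1. Solve the subtour LP and compute the tree $T$ of Lemma 4.
2. Compute the tour of Proposition 5.
3. Compute the tour of Proposition 6 for each $\kappa\in\{2\}\cup\{w_e:e\in Z,\ w_e\le4\}$.
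4. Return the cheapest tour found.

Step 3 uses at most $n$ values of $\kappa$, so the running time is polynomial. Let $A$ be the cost of the returned tour.

Step 3 covers every set of narrow edges that arises for some $\kappa\in[2,4]$. By Proposition 6, every real $\kappa\in[2,4]$ therefore satisfies
$$\Big(2+\frac{3\kappa}2\Big)\big(A-2c(T)\big)\le L-2c(N)-z(\kappa).$$
We integrate this over $[2,4]$. Since all widths are at least 2,
$$\int_2^4z(\kappa)\,d\kappa=\sum_{e\in Z}c_e(4-w_e)^+=I.$$
Also $\int_2^4(2+3\kappa/2)\,d\kappa=13$. Therefore
$$13A\le26c(T)-4c(N)+2L-I.$$
Proposition 5 gives
$$5A\le6c(T)+4c(N)+L+I.$$
Adding the two inequalities cancels both $c(N)$ and $I$. By Lemma 4,
$$18A\le32c(T)+3L\le35L.\qquad∎$$

*Proof of Corollary 2.* Colour the pickup points red and the delivery points blue. Add a red point $r^*$ and a blue point $b^*$, both located at the depot $o$. A route $o,r_1,b_1,\dots,r_n,b_n,o$ gives the tour $b^*,r_1,b_1,\dots,r_n,b_n,r^*,b^*$ of the same cost.

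Conversely, any tour of the enlarged instance consists of two paths from $b^*$ to $r^*$. Each path, read from $b^*$, is a possibly trivial route that leaves the depot empty, alternates pickups and deliveries, and returns empty. Concatenating the two routes serves every point and has the same cost as the tour. Now apply Theorem 1. ∎

## References

1. H.-C. An, R. Kleinberg, D. B. Shmoys. Improving Christofides' algorithm for the s-t path TSP. *J. ACM* 62, 2015.
2. S. Anily, R. Hassin. The swapping problem. *Networks* 22, 1992.
3. A. Baltz, A. Srivastav. Approximation algorithms for the Euclidean bipartite TSP. *Oper. Res. Lett.* 33, 2005.
4. A. Bar-Noy, R. Bar-Yehuda, A. Freund, J. Naor, B. Schieber. A unified approach to approximating resource allocation and scheduling. *J. ACM* 48, 2001.
5. P. Chalasani, R. Motwani. Approximating capacitated routing and delivery problems. *SIAM J. Comput.* 28, 1999.
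6. P. Chalasani, R. Motwani, A. Rao. Algorithms for robot grasp and delivery. *Workshop on the Algorithmic Foundations of Robotics*, 1996.
7. J. Edmonds. Submodular functions, matroids, and certain polyhedra. In *Combinatorial Structures and Their Applications*, 1970.
8. J. Edmonds, E. L. Johnson. Matching, Euler tours and the Chinese postman. *Math. Programming* 5, 1973.
9. A. Frank, B. Korte, E. Triesch, J. Vygen. On the bipartite travelling salesman problem. Technical report, University of Bonn, 1998.
10. J. He, G. Zhang. A better approximation algorithm for $k$-delivery traveling salesman problem. arXiv:2611.40818, 2026.
11. A. R. Karlin, N. Klein, S. Oveis Gharan. A (slightly) improved approximation algorithm for metric TSP. *STOC*, 2021.
12. A. Schrijver. *Combinatorial Optimization: Polyhedra and Efficiency*. Springer, 2003.
13. A. Sebő. Eight-fifth approximation for the path TSP. *IPCO*, 2013.
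14. A. Sebő, A. van Zuylen. The salesman's improved paths through forests. *J. ACM* 66, 2019.
15. M. Sorge. *On Making Directed Graphs Eulerian*. Diploma thesis, Friedrich-Schiller-Universität Jena. arXiv:1101.4283, 2011.
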